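\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Screening and the Absence of Charge Order\\ in the Two-Dimensional Coulomb Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We prove an Imry--Ma theorem for electrons on the square lattice with the unscreened Coulomb repulsion $1/|x-y|$. Arbitrarily weak independent site energies destroy charge order at every filling and every temperature, including zero. The result covers the classical Efros--Shklovskii model, for which simulations had indicated an ordered phase, as well as quantum models with hopping and Hubbard terms. We also show that the free energy has no first-order transition in the disorder strength and that it satisfies a central limit theorem. Earlier rounding theorems bound the interaction across the boundary of a region in absolute value, which requires a summable potential. We instead show that exchanging a disc between two equilibrium states costs at most a constant times its radius. A maximum principle bounds the electrostatic potential uniformly in the volume, and averaging over the center and radius of the disc turns this bound into an estimate with no logarithmic loss.

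\section{Introduction}\label{sec:intro}

The Coulomb glass of \citet{ES} describes electrons on a lattice with random site energies and long-range repulsion. Without disorder, the electrons are expected to crystallize at low temperature, forming a checkerboard at half filling. We ask whether such order survives weak disorder in two dimensions, and show that it does not.

The argument of \citet{IM} compares the disorder energy in a region of diameter $r$ with the cost of changing the phase there. In the plane, the first is of order $r$. For short-range interactions so is the second, and \citet{AW} proved that the disorder prevails. For the Coulomb interaction, the absolute values of the couplings across the boundary add up to order $r^3$ or more. A boundary estimate must therefore come from cancellations between charges. Since the dimension is marginal, the standard argument tolerates no extra logarithm in that estimate.

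Let $\Lambda\subset\Z^2$ be finite. Each site carries $m\ge1$ fermionic modes $c_{x\alpha}$, with occupation number $n_x=\sum_\alpha c_{x\alpha}^*c_{x\alpha}$. Fix a background charge $\nu\in(0,m)$, and put $q_x=n_x-\nu$ on $\Lambda$ and $q_x=0$ elsewhere. For site energies $v\in\R^\Lambda$, define
\begin{equation}\label{eq:H}
 H_\Lambda(v)=\sum_{X\subset\Lambda}\Phi(X)+\frac12\sum_{x\ne y}\frac{q_xq_y}{|x-y|}+\sum_xv_xq_x .
\end{equation}
Here $\Phi$ is a translation-invariant interaction of finite range. Each $\Phi(X)$ is self-adjoint, is generated by the modes in $X$, and commutes with $\sum_{x\in X}n_x$. The Efros--Shklovskii model is the case $m=1$, $\Phi=0$. At temperature $T\ge0$, the free energy is
\[
 F_\Lambda(v)=\min_\omega\{\omega(H_\Lambda(v))-TS(\omega)\},
\]
where $\omega$ runs over all states on the Fock space and $S$ is the von Neumann entropy.

Our main estimate compares the effect of the same change of site energies in two different systems. If bounded fields $v$ and $v'$ differ only in a disc of radius $r$ lying well inside both $\Lambda_1$ and $\Lambda_2$, then
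\begin{equation}\label{eq:intro-exchange}
 |F_{\Lambda_1}(v)-F_{\Lambda_1}(v')-F_{\Lambda_2}(v)+F_{\Lambda_2}(v')|\le Cr .
\end{equation}
To prove this, we exchange the contents of a larger disc $A$ between the two systems. With $\delta$ the difference of the two charge configurations, the Coulomb energy changes by
\begin{equation}\label{eq:cut}
 -I_A(\delta),\qquad I_A(\delta)=\sum_{x\in A,\ y\notin A}\frac{\delta_x\delta_y}{|x-y|}.
\end{equation}

Two facts control this sum. First, a site at high potential tends to be empty, and an empty site is negatively charged. The thermal average of the exponential of the potential therefore cannot have a high maximum, and the potential is bounded in mean square uniformly in the volume. Second, we choose the center and radius of $A$ at random. The potential bound allows each dyadic scale to contribute order $r$ to \eqref{eq:cut}, which would give $r\log r$. After averaging over $A$, Plancherel's theorem sums the scales with no loss.

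\subsection{Charge order, rounding, and Gaussian fluctuations}

Let $(h_x)_{x\in\Z^2}$ be iid. We assume throughout that
\begin{equation}\label{eq:disorder}
 \text{the law of $h_0$ has no atoms, and }\ \E e^{t|h_0|}<\infty\ \text{ for all }t .
\end{equation}
This includes uniform and Gaussian laws of arbitrarily small width. Write $H_L$ and $F_L$ for the Hamiltonian and free energy in $\Lambda_L=\{1,\ldots,L\}^2$. The charges commute, so any function of them is a well-defined observable.

\begin{theorem}[Rounding with Coulomb interactions]\label{thm:main}
For all $m,\nu,\Phi$ as above and every $T\ge0$, the following hold.
\begin{enumerate}
\item[(i)] Let $\omega_L$ be states, depending measurably on $h$, such that
\begin{equation}\label{eq:optimal}
 \E\bigl[\omega_L(H_L(h))-TS(\omega_L)-F_L(h)\bigr]=o(L^2).
\end{equation}
Then
\begin{equation}\label{eq:bragg}
 \E\,\omega_L\Bigl(\sup_{k\in\R^2}\Bigl|L^{-2}\sum_xe^{ik\cdot x}q_x\Bigr|\Bigr)\longrightarrow0 .
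\end{equation}
More generally, for deterministic finite sets $\mathcal P_L\subset[-1,1]^{\Lambda_L}$ with $\log|\mathcal P_L|=o(L^2)$,
\begin{equation}\label{eq:patterns}
 \E\,\omega_L\Bigl(\max_{a\in\mathcal P_L}\Bigl|L^{-2}\sum_xa_xq_x\Bigr|\Bigr)\longrightarrow0 .
\end{equation}
\item[(ii)] The limit $f(W)=\lim_LL^{-2}\,\E[F_L(Wh)-F_L(0)]$ exists and is continuously differentiable in $W\in(0,\infty)$.
\item[(iii)] There is $\sigma\ge0$ such that $L^{-2}\Var F_L(h)\to\sigma^2$ and
\[
 \frac{F_L(h)-\E F_L(h)}{L}\Longrightarrow\mathcal N(0,\sigma^2).
\]
For the Efros--Shklovskii model, $\sigma>0$.
\end{enumerate}
\end{theorem}

Gibbs states and ground states satisfy \eqref{eq:optimal}. They still do after adding to $H_L$ any term of norm $o(L^2)$, such as a boundary field or a vanishing staggered field that favors one crystal. Part (i) thus excludes spontaneous charge order, commensurate or not, even at a wave vector that depends on the sample. Part (ii) excludes a first-order transition as the disorder strength varies.

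\subsection{Long-range interactions and related work}

Simulations find a charge-ordering transition without disorder \citep{MR}, and an ordered phase at weak disorder in three dimensions \citep{GP}. In two dimensions, \citet{BM16} argued that a compact domain has energy proportional to its perimeter, which makes the Imry--Ma comparison marginal. From systems of up to $96^2$ sites, \citet{BMA} concluded that the ground state remains ordered up to a positive critical disorder, where it has a first-order transition. \citet{BM17} reported an ordered phase at positive temperature as well. Theorem~\ref{thm:main} shows that neither the ordered phase nor the first-order transition is present in the thermodynamic limit of \eqref{eq:H}.

The rounding theorem of \citet{AW} was extended to quantum systems by \citet{AGL} and made quantitative by \citet{DHP}. These results bound the interaction across a boundary in norm. For a power law $|x|^{-s}$ in the plane, the threshold for such a bound is $s=3$. This threshold cannot be improved without using the sign of the interaction: \citet{DHM} proved that ferromagnets with $2<s\le3$ remain ordered in a weak random field. We know of no earlier rounding theorem for the Coulomb glass, where $s=1$.

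Maximum principles have been used for continuum Coulomb gases by \citet{LRY} at zero temperature and by \citet{Thoma} at positive temperature. We combine a maximum principle on $\Z^3$ with the energy--entropy inequality \citep{AS}. Averaging Coulomb energies over the position of a cut goes back to \citet{CLY} and \citet{GS}, and we use a smooth form of the kernel decomposition of \citet{FL}. Exchanging a region between two copies is familiar from short-range models \citep{vdB,Sheffield}.

To pass from \eqref{eq:intro-exchange} to small variance, we apply the multiscale inequality of \citet[Theorem~3.1]{Su}, restated as Theorem~\ref{thm:su}. The approximation by independent cells in the proof of (iii) also follows that paper. Recovering the order parameter from single-site conditional expectations of the free energy is due to \citet{AW}.

\subsection{Organization and notation}

Section~\ref{sec:exchange} states the exchange estimate and reduces it to two bounds. Section~\ref{sec:prob} derives uniqueness of the averaged charge, differentiability, and the Gaussian limit. The two bounds are proved in Sections~\ref{sec:screening} and~\ref{sec:circle}, which do not depend on the earlier sections. Section~\ref{sec:order} proves (i) and the positivity of $\sigma$. Section~\ref{sec:scope} describes the limits of the result.

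We write $D(x,R)$ for the closed disc of radius $R$ about $x$, and $D_R=D(0,R)$. Sums over a disc run over its lattice points. For $f$ on $\Z^2$, $\|\nabla f\|^2$ is the sum of $|f(x)-f(y)|^2$ over nearest-neighbor edges. The Gibbs state is $\av\cdot_v$ or $\av\cdot$; at $T=0$ it denotes the limit $T\downarrow0$. Constants $C$ may depend on $m,\nu,\Phi$, the law of $h_0$, and an upper bound for $T$. They do not depend on domains, radii, or the field $v$.

\section{The exchange estimate}\label{sec:exchange}

The following form of \eqref{eq:intro-exchange} allows unbounded fields and a small mismatch between the two systems.

\begin{theorem}[Exchange estimate]\label{thm:exchange}
Let $r\ge1$ and $x_0\in\Z^2$, and let the finite sets $\Lambda_1,\Lambda_2$ contain $D(x_0,4r)\cap\Z^2$. There are weights $w_i\ge0$ on $\Lambda_i$, with $\sum_yw_i(y)\le1$ and $\max_yw_i(y)\le C/r$, having the following property. Whenever $v_i,v_i'\in\R^{\Lambda_i}$ agree outside $D(x_0,r)$ for $i=1,2$,
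\begin{align}
 &|F_{\Lambda_1}(v_1)-F_{\Lambda_1}(v_1')-F_{\Lambda_2}(v_2)+F_{\Lambda_2}(v_2')|\notag\\
 &\qquad\le Cr\Bigl(1+\sum_{i,y}w_i(y)\bigl(e^{C|v_i(y)|}+e^{C|v_i'(y)|}\bigr)\Bigr)
 +m\sum_{x\in D(x_0,4r)}\bigl(|v_1-v_2|+|v_1'-v_2'|\bigr)(x).\label{eq:exchange}
\end{align}
\end{theorem}

\begin{proof}
Take $x_0=0$. On the Fock space of two copies, with charges $q^1$ and $q^2$, put
\[
 H'=H_{\Lambda_1}(v_1)+H_{\Lambda_2}(v_2'),\qquad H''=H_{\Lambda_1}(v_1')+H_{\Lambda_2}(v_2).
\]
In each sum the two terms are even and act on different modes. Their free energies therefore add, and the Gibbs state $\av\cdot$ of $H''$ restricts to the Gibbs state of each copy.

Let $A$ be a disc with $D_r\subset A\subset D_{4r}$, and let $U$ be the unitary that exchanges the two copies of every mode in $A$. The variational principle gives
\[
 F_{\Lambda_1}(v_1)+F_{\Lambda_2}(v_2')-F_{\Lambda_1}(v_1')-F_{\Lambda_2}(v_2)\le\av{U^*H'U-H''}.
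\]
The terms $\Phi(X)$ cancel unless $X$ meets both $A$ and its complement, so they contribute at most $Cr$. The field terms give
\[
 \sum_{x\in A}\bigl[(v_1-v_2)(x)\,q^2_x+(v_2'-v_1')(x)\,q^1_x\bigr],
\]
which is bounded by the last sum in \eqref{eq:exchange}. The Coulomb terms give $-I_A(q^1-q^2)$.

Average over the random disc of Proposition~\ref{prop:circle}. That proposition bounds the Coulomb contribution by
\[
 Cr\Bigl(1+\sum_{z\in\Z^3}\varpi(z)\av{\varphi_1(z)^2+\varphi_2(z)^2}\Bigr),
\]
where $\varphi_i$ is the potential \eqref{eq:potential} of $q^i$. The probability measure $\varpi$ is a mixture of uniform measures on squares and cubes of side at least $r$. Apply Proposition~\ref{prop:screening} and set $w_i(y)=\sum_z\varpi(z)p_{\Lambda_i}(z,y)$. These weights sum to at most one. They are at most $C/r$ because $p_{\Lambda_i}(z,y)\le C/(1+|z-y|)$. Interchanging the primed and unprimed fields gives the other sign.
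\end{proof}

\section{The probabilistic argument}\label{sec:prob}

We first show that the difference of two free energies has small variance in a large block. Its single-site projections then identify the averaged charge. We use throughout that $F_\Lambda$ is concave, is $m$-Lipschitz in each coordinate, and has $(\av{q_x}_v)_x$ as a supergradient at $v$.

\subsection{The variance in one block}

Let $b=2^{J^2}$ with an integer $J\ge20$. A \emph{block} is a square $B$ of $b\times b$ sites. Divide it into $4^J$ equal squares, and repeat until single sites are reached. For a function $Y$ of $h$, let $Y^{(S)}$ be its value after the variables in $S$ are replaced by independent copies.

\begin{theorem}[Su]\label{thm:su}
Let $Y$ be an integrable function of finitely many $h_x$, and let $K>0$. Suppose that
\[
 \E\bigl(|Y-Y^{(S)}|-Kr\bigr)_+^2\le K^2r
\]
for every square $S$ in the subdivision of $B$, where $r$ is the side of $S$. Then
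\[
 \E\Var(Y\mid h_{B^c})\le\frac{32K^2b^2}{\log(J/10)}.
\]
\end{theorem}

This is Theorem~3.1 of \citet{Su}, applied to $Y/b$ with masses $|S|/b^2$ and conditioning variable $h_{B^c}$. In its notation, the height is $J$, $\delta=2^{-J}$, and $\mathcal E_K^{\rm res}\le K^2\sum_r r^{-1}\le2K^2$, where the sum runs over the side lengths. Hence $\varepsilon\le10/J$ and $R\ge J/10$.

Call $B$ \emph{deep} in $\Lambda$ if $\Lambda$ contains every site within distance $4b$ of $B$. Let $\gamma=(\gamma_x)$ be any family of Borel functions with $|\gamma_x(t)|\le1+|t|$, and put
\[
 h^\mu_x=h_x+\mu\gamma_x(h_x).
\]

\begin{lemma}\label{lem:block}
There are numbers $\epsilon_b\to0$ with the following property. If $B$ is deep in $\Lambda$ and in $\Lambda'$, and $|\mu|\le1/b$, then $Y=F_\Lambda(h^\mu)-F_{\Lambda'}(h)$ satisfies
\[
 \E\Var(Y\mid h_{B^c})\le\epsilon_bb^2 .
\]
\end{lemma}

\begin{proof}
A square $S\subset B$ of side $r$ lies in $D(x_0,r)$ for some $x_0\in S$. Let $h'$ be the independent copy used to resample it. Theorem~\ref{thm:exchange} bounds $|Y-Y^{(S)}|$ by
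\[
 Z=Cr\Bigl(1+\sum_{i,y}w_i(y)\bigl(e^{C|h_y|}+e^{C|h'_y|}\bigr)\Bigr)+\frac Cb\sum_{x\in D(x_0,4r)}(1+|h_x|+|h'_x|).
\]
Since $r\le b$ and $\sum_yw_i(y)^2\le C/r$, we have $\E Z\le Cr$ and $\Var Z\le Cr$. Theorem~\ref{thm:su} therefore applies with a constant $K$ independent of $b$.
\end{proof}

\subsection{Uniqueness of the averaged charge}

Let $\mathcal K$ be the set of concave $m$-Lipschitz functions on $\R$ that vanish at zero. It is convex, and compact under locally uniform convergence. By dominated convergence, this convergence implies convergence in the seminorm $\|\psi\|=(\Var\psi(h_0))^{1/2}$.

For $x\in\Lambda$, let $\psi^\mu_{\Lambda,x}(t)$ be $\E F_\Lambda(v)$ with $v_x=t$ and $v_y=h^\mu_y$ for $y\ne x$, minus the same expectation at $t=0$. This function belongs to $\mathcal K$.

\begin{lemma}\label{lem:psi}
There is $\psi\in\mathcal K$ such that, for every $b$ and $\gamma$, every $B$ deep in $\Lambda$, and $|\mu|\le1/b$,
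\begin{equation}\label{eq:psi}
 b^{-2}\sum_{x\in B}\|\psi^\mu_{\Lambda,x}-\psi\|^2\le2\epsilon_b+Cb^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Take $Y$ as in Lemma~\ref{lem:block}. For $x\in B$, the variables $\E[Y\mid h_x]-\E Y$ are the projections of $Y-\E[Y\mid h_{B^c}]$ onto mutually orthogonal subspaces. Up to a constant,
\[
 \E[Y\mid h_x]=\psi^\mu_{\Lambda,x}(h^\mu_x)-\psi^0_{\Lambda',x}(h_x).
\]
Replacing $h_x^\mu$ by $h_x$ costs $C/b$ in $L^2$. Bessel's inequality thus gives \eqref{eq:psi} with $\psi^0_{\Lambda',x}$ in place of $\psi$.

Let $\psi$ be a subsequential limit of $\bar\psi_\ell=\ell^{-2}\sum_{z\in\Lambda_\ell}\psi^0_{\Lambda_\ell,z}$. Choose $\Lambda'=\Lambda_\ell-y$, so that $\psi^0_{\Lambda',x}=\psi^0_{\Lambda_\ell,x+y}$. By convexity, the bound persists when this function is replaced by its average over all $y$ with $B+y$ deep in $\Lambda_\ell$. For each $x\in B$, that average is within $Cb/\ell$ of $\bar\psi_\ell$. Let $\ell\to\infty$ along the subsequence.
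\end{proof}

\begin{proposition}[Linear response]\label{prop:response}
In $\Lambda_L$, put $s^\mu_x(t)=\E[\av{q_x}_{h^\mu}\mid h_x=t]$. Then
\begin{equation}\label{eq:charge}
 \lim_{\mu_0\downarrow0}\ \limsup_{L\to\infty}\ \sup_{\gamma,\,|\mu|\le\mu_0}L^{-2}\sum_x\E|s_x^\mu(h_0)-\psi'(h_0)|^2=0 .
\end{equation}
Moreover, $\E\psi'(h_0)=0$, and as $\mu\to0$,
\begin{equation}\label{eq:response}
 \limsup_{L\to\infty}\ \sup_\gamma L^{-2}\Bigl|\E F_L(h^\mu)-\E F_L(h)-\mu\sum_x\E[\gamma_x(h_0)\psi'(h_0)]\Bigr|=o(|\mu|).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\psi_j\in\mathcal K$, $\|\psi_j-\psi\|\to0$ and $\mu_j\downarrow0$. Suppose also that $s_j(t)$ is a supergradient of $\psi_j$ at a point within $\mu_j(1+|t|)$ of $t$. We claim that $s_j(h_0)\to\psi'(h_0)$ in $L^2$.

Any subsequence has a further subsequence along which $\psi_j\to\psi_\infty$ in $\mathcal K$. Then $\psi_\infty-\psi$ is constant on the support of the law of $h_0$. This support has no isolated points, by \eqref{eq:disorder}. Hence $\psi_\infty'=\psi'$ at every point of the support where both derivatives exist, and $s_j\to\psi_\infty'$ at such a point by concavity. The excluded points are countable and so have probability zero. Bounded convergence proves the claim.

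Now $s_x^\mu(t)$ is a supergradient of $\psi^\mu_{\Lambda_L,x}$ at $t+\mu\gamma_x(t)$. Disjoint deep blocks cover all but a fraction $Cb/L$ of $\Lambda_L$. Take $\mu_0=1/b$. By \eqref{eq:psi} and Markov's inequality, for each $\epsilon>0$ the fraction of sites with $\|\psi^\mu_{\Lambda_L,x}-\psi\|>\epsilon$ tends to zero, uniformly in $\gamma$ and $\mu$, as $L\to\infty$ and then $b\to\infty$. The claim and the bound $|s_x^\mu|\le m$ give \eqref{eq:charge}.

By \eqref{eq:neutral} below, $L^{-2}\sum_x\E\av{q_x}_h\to0$. Hence $\E\psi'(h_0)=0$. Finally, concavity gives
\[
 \mu\sum_x\gamma_x(h_x)\av{q_x}_{h^\mu}\le F_L(h^\mu)-F_L(h)\le\mu\sum_x\gamma_x(h_x)\av{q_x}_h .
\]
Take expectations, and use \eqref{eq:charge} and Cauchy--Schwarz on both sides.
\end{proof}

\subsection{Differentiability and the Gaussian limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
For each $W>0$, the field $Wh$ satisfies \eqref{eq:disorder}. The concave function $W\mapsto L^{-2}\E F_L(Wh)$ has the supergradient $L^{-2}\sum_x\E[h_x\av{q_x}_{Wh}]$, which is bounded by $m\E|h_0|$. By \eqref{eq:charge} at $\mu=0$, it converges to a limit $d(W)$. Thus $f(W)=\int_0^Wd(t)\,dt$ exists and is concave. Equation \eqref{eq:response} with $\gamma_x(t)=t$ gives
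\[
 f((1+\mu)W)-f(W)=\mu Wd(W)+o(|\mu|).
\]
A differentiable concave function is continuously differentiable.
\end{proof}

\begin{proof}[Proof of the limits in Theorem~\ref{thm:main}(iii)]
Let $\ell=b^2$. Place $\lfloor L/\ell\rfloor^2$ disjoint translates $Q$ of $\Lambda_\ell$ in $\Lambda_L$, and put
\[
 Y=F_L(h)-\sum_QF_Q(h).
\]
Partition $\Lambda_L$ into blocks that are deep in some $Q$ and at most $C(b/\ell+\ell/L)L^2$ single sites. Apply the Efron--Stein inequality to this partition. Each block contributes at most $\epsilon_bb^2$, by Lemma~\ref{lem:block}. Each single site contributes at most $4m^2\Var h_0$. Therefore
\[
 \limsup_{L\to\infty}L^{-2}\Var Y\le\epsilon_b+C/b .
\]
The variables $F_Q(h)$ are iid. Their centered sum, divided by $L$, converges in law and in variance to $\mathcal N(0,\sigma_b^2)$, where $\sigma_b^2=\ell^{-2}\Var F_\ell(h)$. Every limit point of $L^{-1}(\Var F_L(h))^{1/2}$ is consequently within $(\epsilon_b+C/b)^{1/2}$ of $\sigma_b$. Letting $b\to\infty$ shows that this sequence and $\sigma_b$ have a common limit $\sigma$. The $L^2$ approximation then gives convergence in law.
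\end{proof}

\section{Screening}\label{sec:screening}

Identify $\Z^2$ with $\Z^2\times\{0\}\subset\Z^3$. Let $\Delta u(z)=\sum_{z'\sim z}(u(z')-u(z))$ on $\Z^3$, and let $G$ be the Green function, so that $-\Delta G=\1_{\{0\}}$. We use the expansion $G(z)=(4\pi|z|)^{-1}+O(|z|^{-3})$ \citep[Theorem~4.3.1]{LL}. For a finitely supported $q:\Z^2\to[-m,m]$, put
\begin{equation}\label{eq:potential}
 \varphi(z)=4\pi\sum_yG(z-y)q_y,\qquad V_x=\sum_{y\ne x}\frac{q_y}{|x-y|}.
\end{equation}
Since $|y|^{-3}$ is summable on the plane,
\begin{equation}\label{eq:poisson}
 -\Delta\varphi=4\pi q,\qquad|\varphi(x)-V_x|\le C\quad(x\in\Z^2).
\end{equation}

\subsection{A single-site inequality}

In the occupation basis, $\Phi(X)$ connects only configurations $\eta,\eta'$ that agree outside $X$ and have the same number of particles in $X$. Its matrix has boundedly many nonzero entries in each row and column. Multiplying these entries by numbers of modulus at most $\epsilon$ therefore gives an operator of norm at most $C\epsilon$.

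\begin{lemma}\label{lem:site}
Let $\kappa=\frac12\min\{\nu,m-\nu\}$. For $x\in\Lambda$ and either sign,
\[
 \pm\av{q_xe^{\pm\varphi(x)}}_v\le-\kappa\av{e^{\pm\varphi(x)}}_v+Ce^{C|v_x|}.
\]
\end{lemma}

\begin{proof}
It suffices to treat $T>0$. Let $H=H_\Lambda(v)$ have eigenvalues $E_i$ and Gibbs weights $p_i$. For any operator $\Gamma$, the inequality $p\log(p/p')\ge p-p'$ gives
\begin{equation}\label{eq:eeb}
 \av{\Gamma^*[H,\Gamma]}=\sum_{i,j}|\Gamma_{ji}|^2p_i(E_j-E_i)=T\sum_{i,j}|\Gamma_{ji}|^2p_i\log\frac{p_i}{p_j}\ge-T\av{\Gamma\Gamma^*}.
\end{equation}
Write $V=V_x$, $c=c_{x\alpha}$, $P=c^*c$ and $f=e^{V/2}$. The operators $f$ and $c$ commute. Take $\Gamma=cf$, so that $\Gamma\Gamma^*\le f^2$. The Coulomb and field terms contribute $-\av{P(V+v_x)f^2}$ to the left side of \eqref{eq:eeb}.

Consider $\Phi=\Phi(X)$. If it connects $\eta$ to $\eta'$, conservation of the particle number in $X$ gives
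\[
 |V(\eta)-V(\eta')|\le C(1+\operatorname{dist}(x,X))^{-2}.
\]
If $x\notin X$, then $\Phi$ commutes with $c$. The Hermitian part of $\Gamma^*[\Phi,\Gamma]$ is then
\[
 P\bigl(f\Phi f-\tfrac12f^2\Phi-\tfrac12\Phi f^2\bigr)=fYf,\qquad
 Y(\eta,\eta')=-2\sinh^2\Bigl(\frac{V(\eta)-V(\eta')}4\Bigr)P(\eta)\Phi(\eta,\eta').
\]
The norm of $Y$ is at most $C(1+\operatorname{dist}(x,X))^{-4}$, which is summable over $X$. For each of the boundedly many $X$ containing $x$,
\[
 \Gamma^*[\Phi,\Gamma]=f\,(c^*\Phi c-Pf\Phi f^{-1})\,f,
\]
and the middle factor has bounded norm. The real part of the total contribution of $\Phi$ is thus at most $C\av{f^2}$. Summing \eqref{eq:eeb} over $\alpha$ yields
\[
 \av{n_xVe^V}\le C(1+|v_x|)\av{e^V}.
\]

For $M\ge1$ we have $e^V\le M^{-1}Ve^V+e^M+1$. Together with \eqref{eq:poisson}, this gives
\[
 \av{n_xe^{\varphi(x)}}\le\frac{C(1+|v_x|)}M\av{e^{\varphi(x)}}+Ce^M .
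\]
Choose $M$ to be a large constant times $1+|v_x|$, so that the coefficient is at most $\kappa$. Subtracting $\nu\av{e^{\varphi(x)}}$ proves the plus case. For the minus case, take $\Gamma=c^*e^{-V/2}$. The same calculation applies with $n_x$, $V$ and $\nu$ replaced by $m-n_x$, $-V$ and $m-\nu$.
\end{proof}

\subsection{The maximum principle}

\begin{proposition}[Potential bound]\label{prop:screening}
For every finite $\Lambda$ there is a kernel $p_\Lambda\ge0$ on $\Z^3\times\Lambda$ with $\sum_yp_\Lambda(z,y)\le1$ and $p_\Lambda(z,y)\le C/(1+|z-y|)$ such that, for all $v$ and $z$,
\[
 \av{\varphi(z)^2}_v\le C+C\sum_yp_\Lambda(z,y)e^{C|v_y|}.
\]
\end{proposition}

\begin{proof}
Let $u=\av{e^{\pm\varphi}}_v$, which tends to one at infinity. Convexity of the exponential gives $-\Delta e^{\pm\varphi}\le\pm4\pi q\,e^{\pm\varphi}$. By Lemma~\ref{lem:site},
\[
 \mathcal Lu\le Ce^{C|v|}\1_\Lambda,\qquad\mathcal L=-\Delta+4\pi\kappa\1_\Lambda .
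\]
Run the walk with generator $\Delta$ from $z$, killing it at rate $4\pi\kappa$ while it is in $\Lambda$. Let $p_\Lambda(z,y)$ be the probability that it is killed at $y$. Then $\sum_yp_\Lambda(z,y)\le1$, $p_\Lambda(z,y)\le4\pi\kappa G(z-y)$, and $\mathcal Lp_\Lambda(\cdot,y)=4\pi\kappa\1_{\{y\}}$. The function
\[
 \tilde u=u-1-\frac C{4\pi\kappa}\sum_yp_\Lambda(\cdot,y)e^{C|v_y|}
\]
satisfies $\mathcal L\tilde u\le0$ and vanishes at infinity. The maximum principle gives $\tilde u\le0$. Finally, use $t^2\le e^t+e^{-t}$.
\end{proof}

\subsection{Charge fluctuations}

For $R\ge1$, let $\varpi_R$ be the average of the uniform probability measures on $[-4R,4R]^2\cap\Z^2$ and $[-4R,4R]^3\cap\Z^3$. The next lemma is deterministic.

\begin{lemma}\label{lem:test}
If $f:\Z^2\to\mathbb C$ is supported in $D_R$, then
\[
 \Bigl|\sum_xq_xf(x)\Bigr|\le CR\,\varpi_R(\varphi^2)^{1/2}\,\|\nabla f\| .
\]
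\end{lemma}

\begin{proof}
Assume $\|\nabla f\|=1$. The Poincar\'e inequality gives $\|f\|_{\ell^2}\le CR$. Put $\lambda(k)=4-2\cos k_1-2\cos k_2$, and define $\tau(k)\in(0,1]$ by $(1-\tau)^2=\lambda\tau$. Extend $f$ to a function $u$ on $\Z^3$ whose Fourier transform in the layer at height $j$ is $\tau^{|j|}\hat f$.

Then $\Delta u=0$ off the plane. On the plane, $-\Delta u$ has transform $(\lambda+2-2\tau)\hat f$. Since $1-\tau\le\sqrt\lambda$, it follows that $\|\Delta u\|_{\ell^2}\le C$. In each layer, $u$ has $\ell^2$ norm at most $CR$, and its differences in all three directions have $\ell^2$ norm at most one.

Choose a cutoff $0\le\chi\le1$ that equals one on $[-R,R]^3$ and vanishes outside $[-2R,2R]^3$, with first and second differences bounded by $C/R$ and $C/R^2$. Since $\chi u=f$ on the plane, summation by parts gives
\[
 4\pi\sum_xq_xf(x)=-\sum_z\varphi(z)\,\Delta(\chi u)(z).
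\]
Here $\Delta(\chi u)$ is supported in $[-4R,4R]^3$. The part $\chi\Delta u$ lies in the plane and has norm at most $C$. The rest has norm at most $C/R$ in each layer, hence at most $CR^{-1/2}$ in total. Apply Cauchy--Schwarz to the two parts.
\end{proof}

Take $R=4L$ and a function $f$ equal to one on $\Lambda_L$ with $\|\nabla f\|\le C$. Lemma~\ref{lem:test} and Proposition~\ref{prop:screening} give the neutrality bound used earlier:
\begin{equation}\label{eq:neutral}
 \E\Bigl\langle\Bigl(\sum_{x\in\Lambda_L}q_x\Bigr)^2\Bigr\rangle_h\le CL^2 .
\end{equation}

\section{The Coulomb energy across a random circle}\label{sec:circle}

Fix $r\ge1$. Let $A=D(\xi,\rho)$, where $\xi$ is uniform in $D_r$ and $\rho$ is independent and uniform in $[2r,3r]$. Then $D_r\subset A\subset D_{4r}$. Put $\varpi=\sum_{j\ge0}2^{-j-1}\varpi_{2^jr}$.

\begin{proposition}[Averaged cut]\label{prop:circle}
Let $\delta:\Z^2\to[-m,m]$ be finitely supported, let $\varphi$ be its potential, and put $M^2=1+\varpi(\varphi^2)$. Then
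\[
 |\E_AI_A(\delta)|\le CrM^2 .
\]
\end{proposition}

By Lemma~\ref{lem:test}, for every $j\ge0$,
\begin{equation}\label{eq:test}
 \Bigl|\sum_x\delta_xf(x)\Bigr|\le C\,2^{3j/2}\,rM\,\|\nabla f\|\qquad\text{if $f$ is supported in }D_{2^jr}.
\end{equation}
Let $\theta:\R^2\to[0,1]$ be $r^{-1}$-Lipschitz, equal to one on $D_{8r}$, and supported in $D_{16r}$. Put $\tilde\delta=\theta\delta$. Then
\begin{equation}\label{eq:split}
 I_A(\delta)=I_A(\tilde\delta)+\sum_{x\in A}\delta_x\Theta(x),\qquad
 \Theta(x)=\sum_{|y|>8r}\frac{(1-\theta(y))\delta_y}{|x-y|}.
\end{equation}
Lemmas~\ref{lem:far} and~\ref{lem:near} bound the two terms and together prove the proposition.

\subsection{Distant charges}

\begin{lemma}\label{lem:far}
We have $\bigl|\E_A\sum_{x\in A}\delta_x\Theta(x)\bigr|\le CrM^2$.
\end{lemma}

\begin{proof}
For $x,x'\in D_{5r}$, write $\Theta(x)-\Theta(x')=\sum_y\delta_yf(y)$. The function $f$ vanishes on $D_{8r}$ and is bounded by $C|x-x'||y|^{-2}$. Its local Lipschitz constant is at most $C|x-x'||y|^{-3}$. A dyadic partition of unity splits it into pieces $f_j$ supported in $D_{2^jr}$, with $\|\nabla f_j\|\le C|x-x'|(2^jr)^{-2}$. Summing \eqref{eq:test} over $j$ gives
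\begin{equation}\label{eq:lip}
 |\Theta(x)-\Theta(x')|\le CM|x-x'|/r .
\end{equation}

Let $\beta$ be the probability weight on $\Z^2$ proportional to $(r-|x|)_+$, and let $V_x$ be defined from $\delta$ as in \eqref{eq:potential}. Then
\[
 \sum_x\beta(x)\Theta(x)=\sum_x\beta(x)V_x-\sum_y\delta_y\theta(y)\beta^*(y),\qquad
 \beta^*(y)=\sum_{x\ne0}\frac{\beta(y+x)}{|x|}.
\]
The first sum on the right is at most $CM$ in absolute value, by \eqref{eq:poisson} and $\beta\le Cr^{-2}$. Since the differences of $\beta$ are at most $Cr^{-3}$, the function $\beta^*$ is bounded by $C/r$ and its differences by $C/r^2$. Thus $\|\nabla(\theta\beta^*)\|\le C/r$, and \eqref{eq:test} bounds the second sum by $CM$. With \eqref{eq:lip}, this shows that $|\Theta|\le CM$ on $D_{5r}$.

The function $\chi(x)=\mathbb P(x\in A)$ is $r^{-1}$-Lipschitz and supported in $D_{4r}$. Hence $\|\nabla(\chi\Theta)\|\le CM$. Apply \eqref{eq:test} to $\chi\Theta$.
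\end{proof}

\subsection{Nearby charges}

\begin{lemma}\label{lem:near}
We have $\E_A|I_A(\tilde\delta)|\le CrM^2$.
\end{lemma}

\begin{proof}
Put $\mathcal S(k)=|\sum_x\tilde\delta_xe^{-ik\cdot x}|^2$. We first show that
\begin{equation}\label{eq:structure}
 \int_{[-\pi,\pi]^2}\frac{\mathcal S(k)}{|k|\,(|k|+r^{-1})}\,dk\le Cr^2M^2 .
\end{equation}
For $f\in\ell^2(\Z^2)$, applying \eqref{eq:test} to $\theta f$ gives
\[
 \Bigl|\sum_x\tilde\delta_xf(x)\Bigr|\le CrM\bigl(\|\nabla f\|+r^{-1}\|f\|_{\ell^2}\bigr).
\]
By duality, $\int_{[-\pi,\pi]^2}\mathcal S(k)(|k|^2+r^{-2})^{-1}dk\le Cr^2M^2$. This handles the region $|k|\ge1/r$. For $|k|<1/r$, the test function $\theta(x)e^{-ik\cdot x}$ gives $\mathcal S(k)\le Cr^2M^2$, and the weight in \eqref{eq:structure} has bounded integral over that region.

Next we decompose the kernel. Choose a nonzero smooth radial function $g\ge0$ supported in the open unit disc. By scaling and rotation invariance, it can be normalized so that
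\[
 \frac1{|x-y|}=\int_0^\infty\int_{\R^2}g\Bigl(\frac{x-z}t\Bigr)g\Bigl(\frac{y-z}t\Bigr)\,dz\,\frac{dt}{t^4}.
\]
For distinct lattice points, only $t\ge1/2$ contributes. Let $U=\sum_{x\in A}\tilde\delta_xg((x-z)/t)$, and let $Y$ be the same sum over all $x$. Then $I_A(\tilde\delta)$ is the integral of $U(Y-U)$. This product vanishes unless $D(z,t)$ meets the circle $\partial A$. Consequently,
\begin{equation}\label{eq:positive}
 |I_A(\tilde\delta)|\le\int_{1/2}^\infty\int_{\R^2}(Y^2+2U^2)\,\1\bigl\{\bigl||z-\xi|-\rho\bigr|\le t\bigr\}\,dz\,\frac{dt}{t^4}.
\end{equation}
We estimate both terms with Plancherel's identity. For real $u\in L^2(\R^2)$, it reads
\[
 \int_{\R^2}\Bigl|\sum_x\tilde\delta_xu(x-z)\Bigr|^2dz=(2\pi)^{-2}\int_{\R^2}\mathcal S(k)|\hat u(k)|^2\,dk .
\]

The sum $Y$ does not depend on $A$, and the indicator in \eqref{eq:positive} has expectation at most $\min\{1,2t/r\}$. The expected contribution of $Y^2$ is therefore at most $C\int_{\R^2}\mathcal SK_1$, where
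\[
 K_1(k)=\int_{1/2}^\infty\min\{1,t/r\}\,|\hat g(tk)|^2\,dt .
\]
Rapid decay of $\hat g$ bounds this by each of $C/|k|$, $C/(r|k|^2)$ and $C/(r|k|^3)$. Hence
\begin{equation}\label{eq:multiplier}
 K_1(k)\le\frac C{r\,|k|\,(|k|+r^{-1})(1+|k|)} .
\end{equation}

For the term $U^2$, the density of $(\xi,\rho)$ is at most $r^{-3}$. The integrand is nonnegative, so we may extend the integral in $\xi$ to all of $\R^2$. Substitute $\zeta=z-\xi$, and put $u_{t,\rho,\zeta}(y)=g(y/t)\1\{|y+\zeta|\le\rho\}$. The expected contribution is at most $C\int_{\R^2}\mathcal SK_2$, where
\[
 K_2(k)=r^{-3}\int_{2r}^{3r}\int_{1/2}^\infty\int_{||\zeta|-\rho|\le t}|\hat u_{t,\rho,\zeta}(k)|^2\,d\zeta\,\frac{dt}{t^4}\,d\rho .
\]
For $\lambda\in[1,2]$ and a rotation $O$,
\[
 \hat u_{\lambda t,\lambda\rho,\lambda O\zeta}(k)=\lambda^2\,\hat u_{t,\rho,\zeta}(\lambda O^{-1}k).
\]
Make this change of variables, enlarge the domain to $\rho\in[r,3r]$ and $t\ge1/4$, and average over $\lambda$ and $O$. At the cost of a constant, this replaces $|\hat u(k)|^2$ by its average over the annulus $|k|\le|k'|\le2|k|$.

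Put $s=\min\{t,r\}$. The function $u=u_{t,\rho,\zeta}$ is bounded, and its support has diameter at most $Cs$. Its total variation is at most $Cs$: the smooth part contributes $Cs^2/t$, and the jump lies on an arc of length at most $Cs$. Thus
\[
 |\hat u|\le Cs^2,\qquad\|u(\cdot+y)-u\|_{L^2}^2\le Cs|y| .
\]
Apply Plancherel to the second bound with $y=(|k|^{-1},0)$ and $y=(0,|k|^{-1})$. It shows that the integral of $|\hat u|^2$ over the annulus is at most $Cs/|k|$. The annular average is therefore at most $Cs^4(1+s|k|)^{-3}$. The domain of $\zeta$ has area at most $Ct(t+r)$. Splitting at $t=r$, we obtain
\[
 K_2(k)\le\frac Cr\int_{1/4}^r\frac{t\,dt}{(1+t|k|)^3}+\frac{Cr}{(1+r|k|)^3}.
\]
The integral is bounded by a constant times each of $r^2$, $|k|^{-2}$ and $|k|^{-3}$. Since $r\ge1$, it follows that $K_2$ also satisfies \eqref{eq:multiplier}.

Finally, $\mathcal S$ is $2\pi\Z^2$-periodic. For $k\in[-\pi,\pi]^2$, the values of the right side of \eqref{eq:multiplier} at the nonzero translates of $k$ sum to at most $C/r$. Hence $\int_{\R^2}\mathcal S(K_1+K_2)$ is at most $C/r$ times the integral in \eqref{eq:structure}.
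\end{proof}

\section{Absence of charge order and nondegeneracy}\label{sec:order}

Proposition~\ref{prop:response} controls the response to one fixed pattern. A state may mix or superpose several patterns, so we first separate them with a smooth partition of unity, as in the IMS localization formula.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Write $N=L^2$, $\omega=\omega_L$ and $\mathcal P=\mathcal P_L$. We may assume that $\mathcal P=-\mathcal P$. Choose $s=s_L\to\infty$ with $s\ge1$ and $s\log|\mathcal P|=o(N)$. Define the diagonal operators
\[
 M_a=\sum_xa_xq_x,\qquad M_*=\max_{a\in\mathcal P}M_a,\qquad
 f_a=\Bigl(\frac{e^{M_a/s}}{\sum_{a'\in\mathcal P}e^{M_{a'}/s}}\Bigr)^{1/2}.
\]
Put $p_a=\omega(f_a^2)$ and $\omega^a=p_a^{-1}\omega(f_a\,\cdot\,f_a)$. We compare the averaged energy, entropy and order parameter of these states with those of $\omega$.

Since $\sum_af_a^2=1$, the matrix of $\sum_af_a\Phi(X)f_a-\Phi(X)$ is that of $\Phi(X)$ multiplied entrywise by
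\[
 -\frac12\sum_a\bigl(f_a(\eta)-f_a(\eta')\bigr)^2 .
\]
When $\Phi(X)$ connects $\eta$ to $\eta'$, we have $f_a(\eta')/f_a(\eta)=e^{O(1/s)}$, so this factor is $O(s^{-2})$. The other terms of $H_L$ commute with $f_a$. Thus
\[
 \sum_ap_a\,\omega^a(H_L(h))\le\omega(H_L(h))+CN/s^2 .
\]
The map $\varrho\mapsto\sum_af_a\varrho f_a$ on density matrices is a unital channel, so it does not decrease entropy. Therefore
\[
 S(\omega)\le S\Bigl(\sum_ap_a\omega^a\Bigr)\le\sum_ap_aS(\omega^a)+\log|\mathcal P| .
\]
Also, $\sum_af_a^2M_a\ge M_*-s\log|\mathcal P|$, because the weights $f_a^2$ have entropy at most $\log|\mathcal P|$. Use $\omega^a$ as a trial state for the field $h-\mu a$, with $\mu>0$ fixed. Averaging with the weights $p_a$ gives
\begin{equation}\label{eq:localized}
 \min_aF_L(h-\mu a)\le\omega(H_L(h))-TS(\omega)-\mu\,\omega(M_*)+o(N),
\end{equation}
with a deterministic error.

Reveal the $h_x$ one at a time. The martingale differences of $F=F_L(h-\mu a)$ are bounded by $m(|h_x|+\E|h_0|)$. Hence $\E e^{t(\E F-F)}\le e^{CNt^2}$ for $0<t\le1$, and
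\[
 \min_a\E F_L(h-\mu a)-\E\min_aF_L(h-\mu a)\le\inf_{0<t\le1}\bigl(t^{-1}\log|\mathcal P|+CNt\bigr)=o(N).
\]
Take expectations in \eqref{eq:localized} and use \eqref{eq:optimal}. This yields
\[
 \mu\limsup_LN^{-1}\E\,\omega(M_*)\le\limsup_LN^{-1}\max_a\E\bigl[F_L(h)-F_L(h-\mu a)\bigr].
\]
The right side is $o(\mu)$, by \eqref{eq:response} with $\gamma_x=-a_x$ and $\E\psi'(h_0)=0$. Letting $\mu\downarrow0$ proves \eqref{eq:patterns}.

For \eqref{eq:bragg}, use the patterns $\cos(k\cdot x)$ and $\sin(k\cdot x)$ with $k$ in a grid of mesh $L^{-2}$ in $[-\pi,\pi]^2$. There are $O(L^4)$ of them. Moving $k$ to the nearest grid point changes the normalized sum by $O(1/L)$.
\end{proof}

\begin{proof}[Proof that $\sigma>0$ for the Efros--Shklovskii model]
Bessel's inequality gives $\Var F_L(h)\ge\sum_x\|\psi^0_{\Lambda_L,x}\|^2$. By Lemma~\ref{lem:psi}, $\sigma\ge\|\psi\|$. Suppose that $\sigma=0$. Then $\psi$ is constant on the support of the law of $h_0$, which is infinite, and $\psi'(h_0)=0$ almost surely.

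If $T>0$, conditioning on all occupation numbers except $n_x$ gives
\[
 -(\psi^0_{\Lambda,x})''(t)=\frac1T\,\E\bigl[\av{n_x}-\av{n_x}^2\bigr]\ge\frac1{4T}\,\E\Bigl\langle\cosh^{-2}\frac{V_x+t}{2T}\Bigr\rangle,
\]
where the field at $x$ is set to $t$. By Proposition~\ref{prop:screening} and \eqref{eq:poisson}, the right side has a positive lower bound, uniformly in $\Lambda$, $x$ and bounded $t$. Since $\psi$ is a limit of averages of these functions, it is strictly concave. It cannot then be constant on an infinite set.

If $T=0$, let $q^*$ be a ground configuration for the constant field $\bar h=\E h_0$. This configuration is deterministic, so its expected energy in the field $h$ is $F_L(\bar h)$. Concavity and \eqref{eq:charge} give
\[
 F_L(\bar h)\le\E F_L(h)+\sum_x\E\bigl[(\bar h-h_x)\av{q_x}_h\bigr]=\E F_L(h)+o(L^2).
\]
The point mass at $q^*$ therefore satisfies \eqref{eq:optimal}. For the pattern $a_x=\operatorname{sign}q_x^*$, however, $\sum_xa_xq_x^*\ge\min\{\nu,1-\nu\}L^2$. This contradicts \eqref{eq:patterns}.
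\end{proof}

\section{Scope of the result}\label{sec:scope}

The repulsive sign of the interaction enters through Lemma~\ref{lem:site}, where it makes the charge at a site oppose a large potential. The absence of atoms in \eqref{eq:disorder} is used to pass from $\psi$ to its derivative and to prove $\sigma>0$. The two limits in Theorem~\ref{thm:main}(iii) hold without it.

The theorem concerns the Hamiltonian \eqref{eq:H} in a square, and all states whose free energy is optimal to leading order. The simulations of \citet{BMA} use periodic minimum-image distances, which we do not treat separately. We give no useful estimate of the length at which order disappears, and the theorem is compatible with well-ordered samples of moderate size. Finally, we prove uniqueness only for the averaged charge in \eqref{eq:charge}. We make no claim about uniqueness of Gibbs states, spin order, or differentiability in the temperature.

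\end{document}
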